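\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[authoryear,round]{natbib}
\usepackage{a4wide}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\bE}{\mathbb E}
\newcommand{\bP}{\mathbb P}
\newcommand{\sE}{\mathsf E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cV}{\mathcal V}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\hs}[1]{[\![#1]\!]}
\allowdisplaybreaks

\title{High-dimensional limits of transmission eigenvalues and universal
conductance fluctuations for weakly disordered wires}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
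\maketitle

\begin{abstract}
We prove universal conductance fluctuations for the Anderson model on a strip
with $N$ propagating channels, in the weak-coupling limit. For all lengths
$1\ll s\ll N$, in units of the mean free path, the conductance is
asymptotically Gaussian with variance $2/(15\beta)$. We also obtain Ohm's law,
the weak localization correction and Dorokhov's bimodal law. The results hold
for a class of matrix diffusions that need not be unitarily invariant, so that
the eigenvalues solve no closed system of SDEs.
\end{abstract}

\section{Introduction}\label{sec:intro}

The high-dimensional behaviour of a matrix diffusion is well understood when
its law is invariant under a large group, because the eigenvalues then solve a
closed system of stochastic differential equations (SDEs). Much less is known
when the eigenvectors enter these equations. This paper deals with one such
process, the transfer matrix of a disordered wire. We write $A^\intercal$ and
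$A^*$ for the transpose and the adjoint of a matrix $A$.

A wire with $N$ channels and length $s$ is described by the Stratonovich
equation
\begin{equation}\label{SDE-M}
 dM_s=\circ\,dZ_s\,M_s,\qquad M_0=I_{2N},\qquad
 Z=\begin{pmatrix}a&b\\ b^*&-a'\end{pmatrix}.
\end{equation}
Here $a,a',b$ are $N\times N$ matrix Brownian motions, and $a,a'$ are
anti-Hermitian. The matrix $M$ preserves the form
$\operatorname{diag}(I,-I)$. Hence the \emph{transmission matrix}
$t=M_{22}^{-1}$ and the \emph{reflection matrix} $r=M_{12}M_{22}^{-1}$ exist
and satisfy $t^*t+r^*r=I$. Let
\[
 \tau=t^*t=I-r^*r,\qquad \tilde\tau=I-rr^*,\qquad g=\tr\tau .
\]
The common eigenvalues $T_1,\dots,T_N\in(0,1]$ of $\tau$ and $\tilde\tau$ are
the \emph{transmission eigenvalues}, and $g$ is the \emph{conductance}. The
index $\beta$ equals $1$ if there is time reversal symmetry and $2$ otherwise.
Two cases of \eqref{SDE-M} are of particular interest.

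\begin{itemize}
\item If the noise is unitarily invariant, the variables $x_i=(1-T_i)/T_i$
solve the DMPK equation of \citet{Dor82} and \citet{MPK88}. With
$d_N=\beta N+2-\beta$, it reads
\begin{equation}\label{DMPK}
 dx_i=2\sqrt{\frac{x_i(1+x_i)}{d_N}}\,dW_i+\Big(1+2x_i+\frac{\beta}{d_N}
 \sum_{j:j\ne i}\frac{x_i+x_j+2x_ix_j}{x_i-x_j}\Big)ds .
\end{equation}
This is a particle system of the form studied by \citet{SYY20}. For $\beta=1$
it is the eigenvalue equation of a generalized Wishart process.

\item The transfer matrix of the Anderson model on a strip converges to a
solution of \eqref{SDE-M} as the disorder tends to zero
\citep{BD10,BBD12,VV14}. The variances of the noise now depend on the
velocities of the channels. The invariance is lost, and so is \eqref{DMPK}.
\end{itemize}

In the metallic regime $1\ll s\ll N$, physicists predict that the details of
the wire are forgotten, apart from a mean free path $\ell$; see the review of
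\citet{Bee97}.
\begin{enumerate}
\item Ohm's law: $g\approx N\ell/s$.
\item Bimodal law: the transmission eigenvalues have density
$\frac{N\ell}{s}\frac1{2T\sqrt{1-T}}$ \citep{Dor84}. As a result, the shot
noise is one third of its Poisson value \citep{BB92}.
\item Weak localization: $\bE g$ differs from the classical conductance by
$\frac13(1-\frac2\beta)$.
\item Universal conductance fluctuations: the variance of $g$ is
$2/(15\beta)$, whatever the width, the length and the disorder
\citep{Alt85,LS85}.
\end{enumerate}

For equation \eqref{DMPK}, the constants were computed from a formal moment
expansion by \citet{Mel88} and \citet{MS91}, and from an exact solution for
$\beta=2$ by \citet{BR94}. Non-rigorous arguments that dispense with the
invariance were given by \citet{MT92} and \citet{Naz94}. \citet{BD10} posed the
problem of proving the conjectured metallic behaviour from the Anderson model
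through its weak-coupling limit. The closest rigorous result that we know is
due to \citet{BBD12}. They proved Ohm's law for the invariant ensembles. They
also showed that the Anderson model gives the DMPK conductance for $\beta=2$,
provided that a further limit makes all velocities equal. For $\beta=1$ they
found a different ensemble even then, and asked whether the difference
disappears for thick wires. We are not aware of a proof of the fourth
prediction for an Anderson model.

We prove all four predictions in the weak-coupling limit, for unequal
velocities, for $\beta=1,2$, and in the whole range $1\ll s\ll N$. In
particular,
\[
 g_s-N\gamma_s\ \Longrightarrow\
 \mathcal N\Big(\frac13\Big(1-\frac2\beta\Big),\ \frac{2}{15\beta}\Big),
\]
where $N\gamma_s\sim N\ell/s$ is the classical conductance. The difference
found by \citet{BBD12} therefore affects none of the four predictions.

Our starting point is the method of \citet{SYY20}, which goes back to
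\citet{RS93}; see \citet{AV26} and \citet{LDNR26} for recent limit theorems
for other closed eigenvalue systems. It\^o's formula is applied to the
empirical measure, the singular interaction becomes a divided difference, and
the resulting equation for the Stieltjes transform is solved by
self-similarity. In our setting the equation is not closed, since it contains
eigenvector weights. The main new step, Lemma~\ref{lem:iso}, shows that these
weights are asymptotically equal to one constant on all the channels that
carry current.

Section~\ref{sec:refl} compares the reflection probabilities with the solution
of a kinetic equation. Section~\ref{sec:eig} identifies the limit of the
empirical measure, and Section~\ref{sec:ucf} treats the fluctuations. The
Anderson model is considered in Section~\ref{sec:anderson}, and the scope of
the results is discussed in Section~\ref{sec:disc}.

\section{Limit equation for the reflection matrix}\label{sec:refl}

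Fix $\beta\in\{1,2\}$ and $K>1$. Complex Brownian motions are understood to be
rotation invariant. The law of $Z$ may depend on $N$ in any way compatible
with the following conditions.
\begin{itemize}
\item[(A)] If $\beta=1$, then $a'=a^\intercal$, $b=b^\intercal$, and the
entries $a_{\mu\nu}$ $(\mu<\nu)$, $b_{\mu\nu}$ $(\mu\le\nu)$ are independent
complex Brownian motions. If $\beta=2$, the entries $a_{\mu\nu},a'_{\mu\nu}$
$(\mu<\nu)$ and all the $b_{\mu\nu}$ are independent complex Brownian motions.
In both cases the diagonals of $a$ and $a'$ form a centred Brownian motion,
possibly correlated, which is independent of these entries.
\item[(B)] There are numbers $\sigma_\mu\in[K^{-1},K]$ with
$\sum_\mu\sigma_\mu=N$ such that, for each $x\in\{a,a',b\}$, the variances
$S_{\mu\nu}=\bE|x_{\mu\nu}(1)|^2$ satisfy
\[
 \max_\mu\sum_\nu\Big(\Big|S_{\mu\nu}-\frac{\sigma_\mu\sigma_\nu}N\Big|
 +\Big|S_{\nu\mu}-\frac{\sigma_\mu\sigma_\nu}N\Big|\Big)\le\frac KN .
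\]
\end{itemize}
The mean free path is $\ell=N^{-1}\sum_\mu\sigma_\mu^{-1}\in[1,K]$. The
invariant ensembles satisfy (A) and (B) with $\sigma_\mu=1$.

\begin{remark}
Let $Z^d$ be the diagonal part of $Z$. Then $e^{-Z^d}M$ has the same
transmission eigenvalues as $M$. It solves \eqref{SDE-M} with the noise
$\int e^{-Z^d}d(Z-Z^d)e^{Z^d}$, which has the law of $Z-Z^d$. After enlarging
$K$, we may therefore assume in all proofs that $a$ and $a'$ have zero
diagonal.
\end{remark}

We identify real vectors, such as $\sigma$, with diagonal matrices, and put
$\av X=N^{-1}\tr(\sigma X)$. The operator and Hilbert--Schmidt norms are
$\|\cdot\|$ and $\|\cdot\|_2$, and $O(\cdot)$ for a matrix refers to the
former. Constants $c,C>0$ depend only on $K$ and on their subscripts, and $N$
is large. For a function $\Phi$ of the process, $\cD\Phi$ denotes its drift
and $\cV\Phi$ the density of its quadratic variation.

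The symbol $\sE$ denotes the average over an independent copy of $(a,a',b)$ at
time one, all other matrices being frozen. The matrix $\sE[xXx^*]$ has
diagonal entries $\sum_\nu \bE|x_{\mu\nu}(1)|^2X_{\nu\nu}$. Its other entries
vanish, except when $\beta=1$ and $x\in\{b,b^*\}$, in which case they are
$S_{\mu\nu}X_{\nu\mu}$. The matrix $\sE[aXa']$ has entries
$-S_{\mu\nu}X_{\nu\mu}$ if $\beta=1$, and vanishes if $\beta=2$. By (B) and
the Schur test, we get for $x\in\{a,a',b,b^*\}$
\begin{gather}
 \sE[xXx^*]=\av X\sigma+O(\|X\|/N),\qquad \sE[aXa']=O(\|X\|/N),\qquad
 \sE[bXb]=0,\label{cov}\\
 \sE|\tr(xX)|^2\le\frac CN\|X\|_2^2,\qquad
 \sE\|XxX'\|_2^2\le\frac CN\|X\|_2^2\|X'\|_2^2 .\label{cov2}
\end{gather}
For vectors $f,h$ and matrices $X,X'$, let
\[
 R(f,h)=\frac1N\tr(frhr^*)=\frac1N\sum_{\mu,\nu}f_\mu|r_{\mu\nu}|^2h_\nu,
 \qquad B(X,X')=\sE\tr(Xb^*X'b).
\]

\begin{lemma}\label{lem:ito}
Assume (A) and (B).
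\begin{itemize}
\item[(i)] Define the bilinear form $\mathcal I$ by
\begin{align}
 \cD\tr(frhr^*)={}&N\big(\av f+R(f,\sigma)\big)\big(\av h+R(\sigma,h)\big)
 \notag\\
 &-2NR(\sigma f,h)-2NR(f,\sigma h)+\mathcal I(f,h).\label{drift-R}
\end{align}
If $\|f\|,\|h\|\le1$, then
\[
 |\mathcal I(f,h)|+\cV\tr(frhr^*)\le C,\qquad
 |\mathcal I(f,1)|+|\mathcal I(1,h)|\le Cg/N .
\]
\item[(ii)] For $k\ge1$ we have $\cV\tr\tau^k\le C_kg/N$ and
\begin{equation}\label{drift-k}
 \cD\tr\tau^k=-kB(\tau^k,\tilde\tau)
 +k\sum_{i=1}^{k-1}B\big(\tau^i,\tilde\tau^{k-i}-\tilde\tau^{k-i+1}\big).
\end{equation}
\item[(iii)] Let $J=\sum_\mu(\tau_{\mu\mu}^2+\tilde\tau_{\mu\mu}^2)$. For
$s\le N$ and $p\ge1$,
\begin{equation}\label{apriori}
 \|g_s\|_{L^p}\le\frac{C_pN}{1+s},\qquad \bE J_s\le\frac{CN}{(1+s)^2}.
\end{equation}
\end{itemize}
\end{lemma}

\begin{proof}
{\bf Step 1.} We derive the equations for $r$ and $t$. Put
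\[
 U=b+ar+ra'-rb^*r,\qquad Y=a'-b^*r,
\]
and let $dU,dY$ be the same expressions with $da,da',db$ in place of $a,a',b$.
By \eqref{SDE-M}, $dr_s=dU$ and $dt_s=t\,dY$ in the Stratonovich sense. The
It\^o corrections are $\frac12\sE[aU+Ua'-Ub^*r-rb^*U]$ and
$\frac12t\,\sE[Y^2-b^*U]$. By \eqref{cov}, the It\^o equations are
\begin{equation}\label{SDE-rt}
 dr_s=dU-\big(\sigma r+r\sigma+O(1/N)\big)ds,\qquad
 dt_s=t\,dY+t\Lambda\,ds,
\end{equation}
where $\Lambda=-\frac12\sE[a'a'^*+b^*b]=-\sigma+O(1/N)$ is diagonal. It follows
that
\begin{equation}\label{SDE-tht}
 d(tht^*)=t(dY\,h+h\,dY^*)t^*+t(\cB h)t^*ds,
\end{equation}
where
\begin{equation}\label{def-B}
 \cB h=\sE[YhY^*]+2\Lambda h
 =\sigma\big(\av h+R(\sigma,h)-2h\big)+O(\|h\|/N).
\end{equation}
The matrix $r^\intercal$ solves the equation of $r$ with the noise
$(a'^\intercal,a^\intercal,b^\intercal)$, which also satisfies (A) and (B).
This substitution replaces $\tau$ by $\tilde\tau^\intercal$, so every estimate
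for $\tau$ has a counterpart for $\tilde\tau$. For $\beta=1$ it also shows that
$r=r^\intercal$ and $\tilde\tau=\tau^\intercal$.

{\bf Step 2.} We prove (i) and (ii). By \eqref{cov},
\[
 \sE[UhU^*]=\big(\av h+R(\sigma,h)\big)(\sigma+r\sigma r^*)+O(1/N).
\]
Together with \eqref{SDE-rt} and \eqref{cov2}, this gives the first bound in
(i). We have $R(1,\sigma)=1-\av\tau$ and $R(1,\sigma h)=\av h-\av{h\tau}$, so
for $f=1$ the right-hand side of \eqref{drift-R} equals
\[
 -\tr\big[\tau\sigma(\av h+R(\sigma,h)-2h)\big]+\mathcal I(1,h).
\]
The left-hand side is $-\cD\tr(h\tau)=-\tr(\tau\,\cB h)$. Thus
$|\mathcal I(1,h)|\le Cg/N$ by \eqref{def-B}, and the same holds for
$\mathcal I(f,1)$ by symmetry.

Now take $h=1$ in \eqref{SDE-tht}. Then $\cB1=-\sE[b^*\tilde\tau b]$ and
$X:=Y+Y^*=-(b^*r+r^*b)$. It\^o's formula for $\tr(tt^*)^k$ gives
\[
 \cD\tr\tau^k=k\tr(\tau^k\cB1)+\frac k2\sum_{i=1}^{k-1}
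 \sE\tr(\tau^iX\tau^{k-i}X).
\]
Since $r\tau^jr^*=\tilde\tau^j-\tilde\tau^{j+1}$, this is \eqref{drift-k}. The
martingale part of $d\tr\tau^k$ is
\begin{equation}\label{mart-k}
 -2k\operatorname{Re}\tr(db^*\,r\tau^k),
\end{equation}
and \eqref{cov2} bounds its quadratic variation.

{\bf Step 3.} We prove (iii). By (ii) and \eqref{cov},
$\cD g\le(-cg^2+Cg)/N$. For $p\ge2$ it follows that
$\cD g^p\le(-cg^{p+1}+C_p)/N$. Hence $y=\bE g^p$ satisfies
$y'\le(-cy^{1+1/p}+C_p)/N$ with $y(0)=N^p$. For a large constant $C_p'$, the
function $(C_p'N/(1+s))^p$ is a supersolution on $[0,N]$. This proves the first
bound.

By \eqref{SDE-rt} and \eqref{cov2},
$\cD\tau_{\mu\mu}\le-c\tau_{\mu\mu}+Cg/N$ and
$\cV\tau_{\mu\mu}\le C\tau_{\mu\mu}/N$. Therefore
$\cD J\le-cJ+C(g^2+g)/N$, and the second bound follows from the first.
\end{proof}

\begin{remark}
For $\varphi(x)=x^k$ we have
$k\sum_{i=1}^{k-1}x^iy^{k-i}=xy\,\frac{\varphi'(x)-\varphi'(y)}{x-y}$. Thus
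\eqref{drift-k} is the analogue of the divided difference formula of
\citet{SYY20}. To leading order, the empirical measure in their formula is
replaced by the spectral measures of $\tau$ and $\tilde\tau$ weighted by
$\sigma$.
\end{remark}

Dropping $\mathcal I$ and the martingale from \eqref{drift-R} leads to
\begin{equation}\label{kinetic}
 \frac{d}{ds}\rho_{\mu\nu}=\frac{q_\mu q_\nu}N
 -2(\sigma_\mu+\sigma_\nu)\rho_{\mu\nu},\qquad
 q_\mu=\sigma_\mu+\sum_\nu\rho_{\mu\nu}\sigma_\nu,\qquad\rho(0)=0 .
\end{equation}
This is the classical equation for the reflection kernel of a slab in
radiative transfer \citep{Cha50}. Let $\theta_\mu=1-\sum_\nu\rho_{\mu\nu}$. We
write $q_s(f)=N^{-1}\sum_\mu q_\mu(s)f_\mu$, define $\theta_s(f)$ in the same
way, and put
\[
 \gamma_s=\theta_s(1),\qquad \cA_sf=\sigma\big(q_s(f)-2f\big).
\]
We call $N\gamma_s$ the \emph{classical conductance}. For $s\le u$, let
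$f_s=P_{s,u}f$ be the solution of $\partial_sf_s=-\cA_sf_s$ with $f_u=f$. Let
$\osc f=\max f-\min f$.

\begin{lemma}\label{lem:kin}
Equation \eqref{kinetic} has a global solution, which is symmetric,
non-negative and substochastic. It has the following properties.
\begin{itemize}
\item[(i)] The limit $\cA_\infty$ exists, and
$\|(\cA_s-\cA_\infty)f\|\le C\|f\|/(1+s)$. It is a Markov generator with
$\osc(e^{s\cA_\infty}f)\le e^{-cs}\osc f$. Its invariant law $\pi$ satisfies
$\pi(\sigma)=\ell^{-1/2}$.
\item[(ii)] We have $c\le(1+s)\gamma_s\le C$ and
$|\theta_s(f)-\gamma_s\pi(f)|\le C\|f\|/(1+s)^2$. Moreover,
$s\gamma_s/\ell\to1$ as $s\to\infty$, uniformly in $N$.
\item[(iii)] For $f_s=P_{s,u}f$ we have $\theta_s(f_s)=\theta_u(f)$ and
\[
 \|f_s\|\le C\frac{1+s}{1+u}\|f\|,\qquad
 \osc f_s\le e^{-c(u-s)}\osc f+\frac{C\|f\|}{1+u}.
\]
\end{itemize}
\end{lemma}

\begin{proof}
Symmetry follows from uniqueness. Initially all the $\rho_{\mu\nu}'$ are
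positive. As long as this remains so, differentiating \eqref{kinetic} gives
$\rho_{\mu\nu}''\ge-4K\rho_{\mu\nu}'$. Hence $\rho$ and $q$ are increasing.
Let $\varepsilon_s=\theta_s(\sigma)$, so that $q_s(1)=2-\varepsilon_s$. Summing
\eqref{kinetic} over $\nu$ gives
\begin{equation}\label{eq-theta}
 \theta_\mu'=\varepsilon q_\mu-2\sigma_\mu\theta_\mu,\qquad\text{hence}\qquad
 \partial_s\theta_s(f)=\theta_s(\cA_sf),\qquad \gamma'=-\varepsilon^2 .
\end{equation}
So $\theta$ stays positive, the solution is global, and
$K^{-1}\le q_\mu\le2K$. Since $K^{-1}\gamma\le\varepsilon\le K\gamma$, we get
$c\le(1+s)\gamma_s\le C$. Integrating the first equation in \eqref{eq-theta}
and using that $\gamma$ decreases, we also get $\theta_\mu(s)\ge c\gamma_s$.

(i) The matrix $\rho$ increases to a doubly stochastic equilibrium of
\eqref{kinetic}. By monotonicity,
$|q_\infty(f)-q_s(f)|\le\varepsilon_s\|f\|$. The chain generated by
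$\cA_\infty$ jumps from $\mu$ at rate $2\sigma_\mu\ge2/K$ to the law
$q_\infty/2$, which does not depend on $\mu$. This gives the contraction of
the oscillation, and $\pi(f)=q_\infty(f/\sigma)/q_\infty(1/\sigma)$. Divide
the equilibrium equation by $N\sigma_\mu\sigma_\nu$ and sum over $\mu,\nu$.
The result is $q_\infty(1/\sigma)^2=4\ell$, so $\pi(\sigma)=\ell^{-1/2}$.

(ii) Suppose $\pi(f)=0$. Then $\|e^{s\cA_\infty}f\|\le2e^{-cs}\|f\|$, and
\[
 \theta_s(f)=\theta_0(e^{s\cA_\infty}f)+\int_0^s
 \theta_x\big((\cA_x-\cA_\infty)e^{(s-x)\cA_\infty}f\big)dx
 =O\Big(\frac{\|f\|}{(1+s)^2}\Big).
\]
Taking $f=\sigma-\ell^{-1/2}$ gives
$(1/\gamma)'=(\varepsilon/\gamma)^2=1/\ell+O(1/(1+s))$, which proves the last
claim.

(iii) The identity follows from \eqref{eq-theta}. Variation of constants gives
\begin{equation}\label{var-const}
 f_s=e^{-2\sigma(u-s)}f+\int_s^u\sigma e^{-2\sigma(x-s)}q_x(f_x)\,dx .
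\end{equation}
As $P_{s,u}$ preserves positivity, it is enough to bound $\|f_s\|$ for $f=1$.
In that case $0\le q_x(f_x)\le C\theta_x(f_x)/\gamma_x=C\gamma_u/\gamma_x$, and
\eqref{var-const} gives the bound. The estimate of the oscillation then follows
from (i) and
\[
 f_s=e^{(u-s)\cA_\infty}f+\int_s^ue^{(x-s)\cA_\infty}
 (\cA_x-\cA_\infty)f_x\,dx .\qedhere
\]
\end{proof}

We now estimate the unnormalized difference
\[
 \delta_s(f,h)=\sum_{\mu,\nu}f_\mu
 \big(|r_{\mu\nu}(s)|^2-\rho_{\mu\nu}(s)\big)h_\nu .
\]
Note that
\begin{equation}\label{g-delta}
 \tr(h\tau_s)=N\theta_s(h)-\delta_s(1,h),\qquad g_s=N\gamma_s-\delta_s(1,1).
\end{equation}
Let $\cH$ be the real Sobolev space $H^1([K^{-1},K])$. A function $f\in\cH$
stands for the vector $(f(\sigma_\mu))_\mu$. The cosine functions give an
orthonormal basis $(e_j)$ of $\cH$ with $\sum_j\|e_j\|_\infty^2<\infty$. For a
bilinear form $\delta$ on $\cH$, let
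$\hs\delta^2=\sum_{j,k}\delta(e_j,e_k)^2$. Replacing $\sigma$ by the variable
of $\cH$ in \eqref{var-const} defines $P_{s,u}$ as an operator on $\cH$ of norm
at most $C$. The same applies to $e^{s\cA_\infty}$, with $q_\infty$ in place of
$q_x$.

\begin{theorem}\label{thm:conc}
Assume (A) and (B). For $1\le u\le N$ there is an event $\Omega_u$ such that,
for all $p\ge2$,
\[
 \bP(\Omega_u^c)\le C_p(u/N)^p,\qquad
 \sup_{s\le u}\big\|\hs{\delta_s}\mathbf 1_{\Omega_u}\big\|_{L^p}\le C_p .
\]
\end{theorem}

\begin{proof}
{\bf Step 1.} Subtracting \eqref{kinetic} from \eqref{drift-R}, we find that
the drift of $\delta_s(f,h)$ is
\[
 \delta_s(\cA_sf,h)+\delta_s(f,\cA_sh)
 +N^{-1}\delta_s(f,\sigma)\delta_s(\sigma,h)+\mathcal I_s(f,h).
\]
Let $0\le u\le N$, $f_s=P_{s,u}f$ and $h_s=P_{s,u}h$. Let $m(f,h)$ be the
martingale part of $\tr(frhr^*)$. Since $\delta_0=0$,
\begin{equation}\label{duhamel}
 \delta_u(f,h)=\Xi_u(f,h)+\frac1N\int_0^u
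 \delta_s(f_s,\sigma)\,\delta_s(\sigma,h_s)\,ds,
\end{equation}
where
\[
 \Xi_u(f,h)=\int_0^udm_s(f_s,h_s)+\int_0^u\mathcal I_s(f_s,h_s)\,ds .
\]

{\bf Step 2.} We show that $\Xi_u$ is of order one, uniformly in $u\le N$. Let
$\|f\|,\|h\|\le1$, and put
\[
 A_s=\frac{1+s}{1+u},\qquad \omega_s=e^{-c(u-s)}+\frac1{1+u}\le CA_s .
\]
By Lemma~\ref{lem:kin}(iii), each of $f_s,h_s$ is a constant of size $O(A_s)$
plus a vector of norm $O(\omega_s)$. Expand by bilinearity, and recall that
$\tr(rr^*)=N-g$. Lemma~\ref{lem:ito}(i) and (ii) give
\[
 |\mathcal I_s(f_s,h_s)|+\cV\tr(f_srh_sr^*)
 \le C\big(A_s^2g_s/N+\omega_s^2\big).
\]
By \eqref{apriori}, the integral of the right-hand side over $[0,u]$ has $L^p$
norm at most $C_p$. The Burkholder--Davis--Gundy inequality therefore gives
$\|\Xi_u(f,h)\|_{L^p}\le C_p\|f\|\|h\|$ for all $f,h$. Summing over the basis
with Minkowski's inequality, we obtain
\begin{equation}\label{Xi-bound}
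 \sup_{u\le N}\big\|\hs{\Xi_u}\big\|_{L^p}\le C_p .
\end{equation}

{\bf Step 3.} The integrand in \eqref{duhamel} is a bilinear form of rank one
in $(f,h)$, and $P_{s,u}$ is bounded on $\cH$. Hence, for a constant $C_*$,
\[
 \hs{\delta_v}\le\hs{\Xi_v}+\frac{C_*}N\int_0^v\hs{\delta_s}^2ds,
 \qquad v\le N.
\]
Let
\[
 \Omega_u=\Big\{\frac{C_*}N\int_0^u(\hs{\Xi_s}+1)^2ds<1\Big\}.
\]
On $\Omega_u$, the continuous function
$v\mapsto\frac{C_*}N\int_0^v\hs{\delta_s}^2ds$ cannot reach $1$ in $[0,u]$.
Thus $\hs{\delta_v}\le\hs{\Xi_v}+1$ for $v\le u$. Both assertions now follow
from \eqref{Xi-bound} and Markov's inequality.
\end{proof}

\section{Limit of empirical measure for transmission eigenvalues}
\label{sec:eig}

We call a sequence $u=u_N$ \emph{metallic} if $u\to\infty$ and $u/N\to0$. The
notation $o_P$ refers to convergence in probability along every metallic
sequence. Most transmission eigenvalues are then close to zero, so we consider
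the weighted empirical measure
\[
 L_N(u)=\frac{u}{N\ell}\sum_{i=1}^NT_i(u)\,\delta_{T_i(u)},
\]
where $\delta_T$ is the Dirac mass at $T$. The next lemma closes the equation
\eqref{drift-k}.

\begin{lemma}\label{lem:iso}
Assume (A) and (B). For $1\le u\le N$,
\begin{equation}\label{iso}
 \bE\big\|\tau_u^{1/2}\sigma\tau_u^{1/2}-\ell^{-1/2}\tau_u\big\|_2^2
 \le C\,\frac Nu\Big(\frac1u+\frac uN\Big).
\end{equation}
Moreover, for every $k\ge1$,
\begin{equation}\label{iso-k}
 \tr(\sigma\tau_u^k)=\ell^{-1/2}\tr\tau_u^k+o_P(N/u).
\end{equation}
Both statements also hold for $\tilde\tau$.
\end{lemma}

\begin{proof}
Let $h=\sigma-\ell^{-1/2}$ and $h_s=e^{(u-s)\cA_\infty}h$. Since $\pi(h)=0$, we
have $\|h_s\|\le Ce^{-c(u-s)}$. Also $\|h_s\|_\cH\le C$. The left-hand side of
\eqref{iso} is $\bE\Phi_u$, where $\Phi_s=\|t_sh_st_s^*\|_2^2$. By
\eqref{SDE-tht}, the drift of $\Phi_s$ is
\[
 2\tr\big[\tau h_s\tau(\cB h_s-\cA_\infty h_s)\big]
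 +\sE\|t(Yh_s+h_sY^*)t^*\|_2^2 .
\]
The second term is at most $C\|h_s\|^2g^2/N$, by \eqref{cov2}. For the first,
\eqref{def-B} gives
\[
 \cB h_s=\cA_sh_s+N^{-1}\delta_s(\sigma,h_s)\,\sigma+O(1/N).
\]
We always have $|\delta_s(\sigma,h_s)|\le CN$. Therefore
\[
 \|\cB h_s-\cA_\infty h_s\|\le C\eta_s,\qquad
 \eta_s=\frac1{1+s}+\min\Big(1,\frac{\hs{\delta_s}}N\Big).
\]
Theorem~\ref{thm:conc} gives $\|\eta_s\|_{L^2}\le C/(1+s)+Cu/N$. Since
\[
 \bE\Phi_u\le CNe^{-cu}+C\int_0^ue^{-c(u-s)}\,
 \bE\big[g_s\eta_s+g_s^2/N\big]ds,
\]
the estimate \eqref{iso} follows from \eqref{apriori}.

For $k\ge2$ we have
$|\tr(h\tau^k)|\le\|\tau^{1/2}h\tau^{1/2}\|_2\sqrt g$, which is $o_P(N/u)$.
For $k=1$, we combine \eqref{g-delta}, Lemma~\ref{lem:kin}(ii) and
Theorem~\ref{thm:conc} to get $\tr(h\tau_u)=O(N/u^2)+O_P(1)=o_P(N/u)$.
\end{proof}

We shall use the following consequence of dominated convergence. Suppose that
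$X_N(s)$ is bounded in $L^2$, uniformly in $N$ and $s\le N$, and that
$X_N(u)=x+o_P(1)$ for a constant $x$. Then, for every metallic $u$,
\begin{equation}\label{dom}
 \int_0^1\bE|X_N(vu)-x|\,dv\longrightarrow0,
\end{equation}
because $vu$ is metallic for each fixed $v>0$.

\begin{theorem}\label{thm:bimodal}
Assume (A) and (B), and let $u$ be metallic. Then $L_N(u)$ converges weakly,
in probability, to the probability measure $\dfrac{dT}{2\sqrt{1-T}}$ on
$[0,1]$.
\end{theorem}

\begin{proof}
It suffices to prove that, for all $k\ge1$,
\[
 y_k(u):=\frac u{N\ell}\tr\tau_u^k=c_k+o_P(1),\qquad
 c_k:=\int_0^1\frac{T^{k-1}\,dT}{2\sqrt{1-T}} .
\]
For $k=1$ this follows from \eqref{g-delta}, Lemma~\ref{lem:kin}(ii) and
Theorem~\ref{thm:conc}. In the sums below, $i,j\ge1$.

{\bf Step 1.} We obtain a closed equation. By \eqref{cov},
$B(\tau^i,\tilde\tau^j)=N\av{\tau^i}\av{\tilde\tau^j}+O(g/N)$. Inserting this
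and \eqref{iso-k} into \eqref{drift-k}, we get at time $u$
\begin{equation}\label{closed}
 \frac{u^2}{N\ell}\,\cD\tr\tau^k
 =k\Big(\sum_{i+j=k}y_iy_j-\sum_{i+j=k+1}y_iy_j\Big)+o_P(1).
\end{equation}

{\bf Step 2.} We exhibit a self-similar solution. Without the error and the
martingale, \eqref{closed} says that the Stieltjes-type transform
$F_s(z)=(N\ell)^{-1}\tr[z\tau_s(1-z\tau_s)^{-1}]$ satisfies
\begin{equation}\label{burgers}
 \partial_sF=z\,\partial_z\big[(1-1/z)F^2\big].
\end{equation}
Up to a change of variables, this is the equation that \citet{MP89} derived
from \eqref{DMPK}. Let $F(z)=\sum_kc_kz^k$. For $z=\sin^2\phi$, the
substitution $T=1-x^2$ gives
\[
 F(z)=\int_0^1\frac{z\,dx}{1-z+zx^2}=\phi\tan\phi .
\]
Since $(1-1/z)F^2=-\phi^2$ and $z\partial_z=\frac12\tan\phi\,\partial_\phi$,
the function $F(z)/s$ solves \eqref{burgers}. Comparing coefficients and using
$c_1=1$, we get for $k\ge2$
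\begin{equation}\label{recursion}
 (2k-1)c_k=k\Big(\sum_{i+j=k}c_ic_j
 -\sum_{\substack{i+j=k+1\\ i,j\ge2}}c_ic_j\Big).
\end{equation}

{\bf Step 3.} We conclude by induction on $k\ge2$. Let
$X_N(s)=2ky_k(s)+\frac{s^2}{N\ell}\cD\tr\tau_s^k$. It is bounded in $L^2$ for
$s\le N$, by \eqref{apriori}. By \eqref{closed},
\[
 X_N=2ky_k(1-y_1)+k\Big(\sum_{i+j=k}y_iy_j
 -\sum_{\substack{i+j=k+1\\ i,j\ge2}}y_iy_j\Big)+o_P(1).
\]
The induction hypothesis and \eqref{recursion} show that
$X_N=(2k-1)c_k+o_P(1)$. Apply It\^o's formula to $s^{2k}\tr\tau_s^k$. By
Lemma~\ref{lem:ito}, its martingale part has variance at most $C_ku^{4k}$ at
time $u$. Hence
\[
 y_k(u)=\int_0^1v^{2k-2}X_N(vu)\,dv+O_P(u/N),
\]
which tends to $c_k$ by \eqref{dom}.
\end{proof}

We have $c_1=1$, $c_2=2/3$ and $c_3=8/15$. With \eqref{apriori}, the first two
values give Ohm's law and the suppression of shot noise.

\begin{corollary}\label{cor:ohm}
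Under the conditions of Theorem~\ref{thm:bimodal}, at time $u$ and in every
$L^p$ with $p<\infty$,
\[
 \frac{u\,g}{N\ell}\longrightarrow1,\qquad
 \frac{\sum_iT_i(1-T_i)}{\sum_iT_i}\longrightarrow\frac13 .
\]
\end{corollary}

\section{Fluctuations of the conductance}\label{sec:ucf}

We now come to the main result. The conductance diverges, but its fluctuations
need no normalization.

\begin{theorem}\label{thm:ucf}
Assume (A) and (B), and let $u$ be metallic. Then
\[
 g_u-N\gamma_u\ \Longrightarrow\
 \mathcal N\Big(\frac13\Big(1-\frac2\beta\Big),\ \frac2{15\beta}\Big),
\]
with convergence of all moments. In particular,
$\operatorname{Var}(g_u)\to2/(15\beta)$.
\end{theorem}

\begin{proof}
{\bf Step 1.} We reduce the problem to a scalar stochastic integral. Take
$f=h=1$ in \eqref{duhamel}. On $\Omega_u$, the integral there has $L^p$ norm
$O(u/N)$, by Theorem~\ref{thm:conc}. On the complement, \eqref{apriori} and
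\eqref{Xi-bound} give
\[
 \big\|\big(g_u-N\gamma_u+\Xi_u(1,1)\big)\mathbf 1_{\Omega_u^c}\big\|_{L^p}
 \le C_p\frac Nu\,\bP(\Omega_u^c)^{1/(2p)}\longrightarrow0 .
\]
By \eqref{g-delta}, it follows that $g_u-N\gamma_u+\Xi_u(1,1)\to0$ in every
$L^p$. In particular $g_u-N\gamma_u$ is bounded in every $L^p$, and it remains
to prove convergence in law.

Put $\alpha_s=\gamma_u/\gamma_s$. As $\osc1=0$, Lemma~\ref{lem:kin}(iii) gives
$P_{s,u}1=\alpha_s+O(1/u)$. Replace $P_{s,u}1$ by $\alpha_s$ in $\Xi_u(1,1)$.
By Lemma~\ref{lem:ito}(i), the error in the stochastic integral has variance
$O(1/u)$. The error in the other integral has $L^1$ norm at most
\[
 C\int_0^u\Big(\frac{\bE g_s}{Nu}+\frac1{u^2}\Big)ds
 =O\Big(\frac{\log u}u\Big).
\]
Writing $m^g=-m(1,1)$ for the martingale part of $g$, we arrive at
\begin{equation}\label{reduced}
 g_u-N\gamma_u=\int_0^u\alpha_s^2\,dm^g_s
 -\int_0^u\alpha_s^2\,\mathcal I_s(1,1)\,ds+o_P(1).
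\end{equation}

{\bf Step 2.} We compute $\mathcal I(1,1)$ and $\cV g$. By \eqref{drift-R} and
\eqref{drift-k},
$\mathcal I(1,1)=B(\tau,\tilde\tau)-N\av\tau\av{\tilde\tau}$. Let $S$ be the
array of variances of $b$. For $\beta=1$, recall that
$\tilde\tau=\tau^\intercal$ and note that $r\tau=r-rr^*r$ is symmetric. From
(A) and \eqref{mart-k},
\begin{align*}
 B(\tau,\tilde\tau)&=\sum_{\mu,\nu}S_{\mu\nu}\tilde\tau_{\mu\mu}\tau_{\nu\nu}
 +\Big(\frac2\beta-1\Big)\sum_{\mu\ne\nu}S_{\mu\nu}|\tau_{\mu\nu}|^2,\\
 \cV g&=\frac4\beta\sum_{\mu\ne\nu}S_{\mu\nu}|(r\tau)_{\mu\nu}|^2
 +2\sum_\mu S_{\mu\mu}|(r\tau)_{\mu\mu}|^2 .
\end{align*}
We have $|\tau_{\mu\nu}|^2\le\tau_{\mu\mu}\tau_{\nu\nu}$. Since
$r\tau=\tilde\tau^{1/2}r\tau^{1/2}$, we also have
$|(r\tau)_{\mu\nu}|^2\le\tilde\tau_{\mu\mu}\tau_{\nu\nu}$. By (B), replacing
$S_{\mu\nu}$ by $\sigma_\mu\sigma_\nu/N$ and adjusting the diagonal terms
therefore costs $O(J/N)$. With $Q=\tau^{1/2}\sigma\tau^{1/2}$ and
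$\tilde Q=\tilde\tau^{1/2}\sigma\tilde\tau^{1/2}$, this gives
\[
 \mathcal I(1,1)=\Big(\frac2\beta-1\Big)\frac{\tr Q^2}N+O(J/N),\qquad
 \cV g=\frac4{\beta N}\tr(\tilde QrQr^*)+O(J/N).
\]
At a metallic time $u$ we have $J/N=o_P(1/u)$ by \eqref{apriori}. By
\eqref{iso} and the Cauchy--Schwarz inequality,
\[
 \tr Q^2=\ell^{-1}\tr\tau^2+o_P(N/u),\qquad
 \tr(\tilde QrQr^*)=\ell^{-1}\tr(\tau^2-\tau^3)+o_P(N/u).
\]
Theorem~\ref{thm:bimodal} now yields
\begin{equation}\label{rates}
 u\,\mathcal I_u(1,1)=\frac23\Big(\frac2\beta-1\Big)+o_P(1),\qquad
 u\,\cV g_u=\frac4\beta\Big(\frac23-\frac8{15}\Big)+o_P(1).
\end{equation}

{\bf Step 3.} By Lemma~\ref{lem:ito}, both $s\,\mathcal I_s(1,1)$ and
$s\,\cV g_s$ are bounded in $L^2$ for $s\le N$. By Lemma~\ref{lem:kin}(ii),
$\alpha_{vu}\to v$ for fixed $v>0$, and $\alpha_{vu}\le Cv$ when $vu\ge1$. The
times $s\le1$ are negligible, since $\alpha_s=O(1/u)$ there. Hence
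\eqref{dom} and \eqref{rates} give, in probability,
\begin{align*}
 \int_0^u\alpha_s^2\,\mathcal I_s(1,1)\,ds&\longrightarrow
 \frac23\Big(\frac2\beta-1\Big)\int_0^1v\,dv=\frac13\Big(\frac2\beta-1\Big),\\
 \int_0^u\alpha_s^4\,\cV g_s\,ds&\longrightarrow
 \frac8{15\beta}\int_0^1v^3\,dv=\frac2{15\beta}.
\end{align*}
The stochastic integral in \eqref{reduced} is thus the terminal value of a
continuous martingale whose quadratic variation tends to $2/(15\beta)$. By the
Dambis--Dubins--Schwarz theorem, it converges in law to
$\mathcal N(0,2/(15\beta))$. The theorem follows from \eqref{reduced}.
\end{proof}

\section{Application to the Anderson model on a strip}\label{sec:anderson}

Consider the eigenvalue equation
\begin{equation}\label{anderson}
 \psi_{n+1}+\psi_{n-1}+\kappa H_\perp\psi_n+\lambda V_n\psi_n=E\psi_n,
 \qquad\psi_n\in\mathbb C^N,\quad n\in\mathbb Z,
\end{equation}
where $0<\kappa<1$ and $|E|<2-2\kappa$ are fixed. For $1\le n\le n_0$, the
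matrices $V_n$ are diagonal, with real i.i.d.\ entries of mean zero and
variance one. For other $n$ they vanish. We treat two cross-sections.
\begin{itemize}
\item \emph{Strip} $(\beta=1)$. Here $H_\perp$ is the adjacency matrix of a
path. Its eigenvalues are $\epsilon_\mu=2\cos\frac{\pi\mu}{N+1}$, with
eigenvectors $\varphi_\mu(j)=\sqrt{\frac2{N+1}}\sin\frac{\pi\mu j}{N+1}$.
\item \emph{Tube with magnetic flux} $(\beta=2)$. Here $N$ is odd, and
$H_\perp$ is the hopping matrix of a cycle with flux $\pi/2$. Its eigenvalues
are $\epsilon_\mu=2\cos\frac{2\pi\mu+\pi/2}N$, with eigenvectors
$\varphi_\mu(j)=N^{-1/2}e^{2\pi i\mu j/N}$.
\end{itemize}
In both cases the $\epsilon_\mu$ are distinct. Define $k_\mu\in(0,\pi)$ by
$2\cos k_\mu=E-\kappa\epsilon_\mu$, and put
\[
 v_\mu=2\sin k_\mu,\qquad w=\frac1N\sum_\mu\frac1{v_\mu},\qquad
 \sigma_\mu=\frac1{wv_\mu}.
\]
The velocities $v_\mu$ are bounded below, uniformly in $N$. Define the
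amplitudes $\xi(n),\zeta(n)\in\mathbb C^N$ of a solution by
\[
 \psi_m=\sum_\mu v_\mu^{-1/2}\big(\xi_\mu(n)e^{ik_\mu m}
 +\zeta_\mu(n)e^{-ik_\mu m}\big)\varphi_\mu,\qquad m\in\{n,n+1\}.
\]
The transfer matrix $M^\lambda_n$ maps $(\xi(0),\zeta(0))$ to
$(\xi(n),\zeta(n))$. The transmission eigenvalues and the Landauer conductance
of the sample are defined from $M^\lambda_{n_0}$ as in
Section~\ref{sec:intro}.

\begin{theorem}\label{thm:anderson}
For all but countably many $E\in(-2+2\kappa,2-2\kappa)$, the following holds.
Let $u$ be metallic, and let $n_0=\lfloor u/(\lambda w)^2\rfloor$. Then the
conclusions of Theorem~\ref{thm:bimodal}, Corollary~\ref{cor:ohm} and
Theorem~\ref{thm:ucf} hold for \eqref{anderson}, when first $\lambda\to0$ and
then $N\to\infty$. In particular,
\[
 \lim_{N\to\infty}\lim_{\lambda\to0}\operatorname{Var}(g)=\frac2{15\beta}.
\]
\end{theorem}

\begin{proof}
We show that, for fixed $N$, the transfer matrix converges in law to a solution
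of \eqref{SDE-M} satisfying (A) and (B), with $K$ independent of $N$. This is
enough, because the transmission eigenvalues are bounded continuous functions
of $M$. Diffusion limits of this kind are due to \citet{BD10}, \citet{BBD12}
and \citet{VV14}. We give the argument in order to identify the variances.

{\bf Step 1.} We exclude resonances. The functions
$dk_\mu/dE=-(4-(E-\kappa\epsilon_\mu)^2)^{-1/2}$ are linearly independent,
because their singularities are distinct. So every non-trivial integer
combination of the $k_\mu$ is a non-constant analytic function of $E$. Outside
a countable set of energies, no such combination lies in $2\pi\mathbb Z$, for
any $N$. Fix $E$ outside this set.

{\bf Step 2.} Let $D_n=\operatorname{diag}(e^{ik_\mu n})$ and
$(W_n)_{\mu\nu}=(v_\mu v_\nu)^{-1/2}\varphi_\mu^*V_n\varphi_\nu$. Equation
\eqref{anderson} is equivalent to
\[
 M_n^\lambda=(I+\lambda Z_n)M^\lambda_{n-1},\qquad
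 Z_n=i\begin{pmatrix}D_n^*W_nD_n&D_n^*W_nD_n^*\\
 -D_nW_nD_n&-D_nW_nD_n^*\end{pmatrix}.
\]
By the Lindeberg functional central limit theorem, the martingales
$Z^\lambda(s)=\lambda\sum_{n\le s/(\lambda w)^2}Z_n$ converge to a Brownian
motion $Z$. Its covariance is $w^{-2}$ times the Ces\`aro limit of the
covariances of the $Z_n$.

We use the following case of \citet[Theorem~5.4]{KP91}. If martingales
$Z^\lambda$ converge in law to a Brownian motion $Z$, and their expected
quadratic variations at each time are bounded, then the solutions of
$dM=dZ^\lambda M_-$ converge in law to the solution of the It\^o equation
$dM=dZ\,M$. Since $Z_n^2=0$, we have $\bE[Z(1)^2]=0$. The It\^o equation
therefore coincides with \eqref{SDE-M}.

{\bf Step 3.} We check (A) and (B). The $(\mu,\nu)$ entries of the blocks
$a,a',b$ of $Z_n$ have the form $i(W_n)_{\mu\nu}e^{in\omega}$, with
frequencies $\omega=k_\nu-k_\mu$, $k_\mu-k_\nu$ and $-k_\mu-k_\nu$
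respectively. By Step~1, all limiting entries are complex Brownian motions,
except the diagonals of $a$ and $a'$, which are independent of the others.
Apart from anti-Hermitian symmetry, the only other possible correlations are
between $a_{\mu\nu}$ and $a'_{\nu\mu}$, and between $b_{\mu\nu}$ and
$b_{\nu\mu}$, for $\mu\ne\nu$.

For the strip, $W_n$ is symmetric, so these pairs are equal. For the tube,
their covariance is proportional to $\sum_je^{4\pi i(\nu-\mu)j/N}$, which
vanishes since $N$ is odd. This proves (A). The variances are
$S_{\mu\nu}=\sigma_\mu\sigma_\nu\sum_j|\varphi_\mu(j)\varphi_\nu(j)|^2$. They
equal $\sigma_\mu\sigma_\nu/N$ for the tube, and
\[
 \frac{\sigma_\mu\sigma_\nu}{N+1}\Big(1+\frac12\mathbf 1_{\{\mu=\nu\}}
 +\frac12\mathbf 1_{\{\mu+\nu=N+1\}}\Big)
\]
for the strip. Thus (B) holds, with $K$ depending only on $E$ and $\kappa$.
\end{proof}

\section{Discussion on the invariance assumption and the range of validity}
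\label{sec:disc}

The derivation of \eqref{DMPK} assumes that the eigenvectors of $\tau$ are
uniformly distributed. This would give $\bE\tr(\sigma\tau)=\bE g$. By
\eqref{iso-k} and \eqref{apriori}, the ratio of the two sides is instead
asymptotic to $\ell^{-1/2}$, which is smaller than one when the velocities are
unequal. The assumption is therefore false for the Anderson model, even for
long and thick wires. Its predictions survive because the bias is the same for
all channels that carry current. It only changes the unit of length, and the
factor $\ell$ cancels in \eqref{rates}.

The condition $u/N\to0$ in Theorem~\ref{thm:ucf} cannot be weakened. If
$u\ge cN$, then $N\gamma_u$ is bounded and $g_u\ge0$, which rules out a
non-degenerate Gaussian limit.

Theorem~\ref{thm:anderson} has two restrictions. First, the disorder tends to
zero before the width tends to infinity, and we prove nothing at fixed
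$\lambda$. Second, the condition $|E|<2-2\kappa$ excludes evanescent channels
and channels of vanishing velocity. For the latter, the rates $\sigma_\mu$ are
unbounded and (B) fails.

\end{document}
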